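\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\P{\mathbb{P}}
\def\D{\mathcal{D}}
\def\Res{\mathcal{R}}
\def\En{\mathcal{E}}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\ges{\gtrsim}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Random matching in 2d is governed by effective resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to universal constants, the mean Kantorovich distance between an arbitrary law on $\R^2$ and its empirical measure, and we characterize the laws for which the Lipschitz functions form a Donsker class. Both answers are given by an optimized effective resistance, and neither can be read off from the masses of dyadic squares. The proof turns a vector-valued Lipschitz function into a random scalar one by controlling a two-dimensional state across scales.
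\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on $\R^2$ with finite first moment, let $X_1,X_2,\dots$ be independent points of law $\mu$, and let $\mu_n=\frac1n\sum_{i\le n}\delta_{X_i}$. We study the mean of the Kantorovich distance
\[
W_1(\mu_n,\mu)=\|\mu_n-\mu\|,\qquad \|m\|:=\sup\Big\{\int h\,dm\ \Big|\ \Lip h\le1\Big\}.
\]
Up to a factor of two\footnote{by Jensen's inequality and the triangle inequality}, this mean is the expected cost per point of the shortest matching between two independent samples of size $n$. The problem is to find its order of magnitude for every $\mu$ and every $n$, with constants that depend on neither. In particular, $\mu$ may be singular and may have unbounded support.

\medskip

The answer is formulated in electrical terms. A \emph{conductivity} is a function $\sigma\ge0$ on $\R^2$ with $\int\sigma=1$. It defines the effective resistance
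\[
R_\sigma(x,y):=\sup\Big\{(h(x)-h(y))^2\ \Big|\ h\mbox{ Lipschitz},\ \int\sigma|\nabla h|^2\le1\Big\}\in[0,\infty].
\]
We distribute the conducting material so as to minimize the mean resistance between two sample points:
\[
\Res(\mu):=\inf_\sigma\Big(\iint R_\sigma(x,y)\,d\mu(x)\,d\mu(y)\Big)^{\frac12}.
\]

\begin{theorem}\label{thm:main}
For every probability measure $\mu$ on $\R^2$ with finite first moment and every $n\ge1$,\footnote{We write $A\les B$ if $A\le CB$ with a universal constant $C$, and $A\sim B$ if $A\les B\les A$.}
\[
\EE W_1(\mu_n,\mu)\sim\inf_\nu\Big\{W_1(\mu,\nu)+\frac{\Res(\nu)}{\sqrt n}\Big\},
\]
where $\nu$ runs over the probability measures on $\R^2$.
\end{theorem}

The same quantity decides whether the central limit theorem holds. Let $\mathcal F$ be the completion under $\|\cdot\|$ of the signed measures with zero mass and finite first moment.

\begin{theorem}\label{thm:clt}
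For $\mu$ as above, the following are equivalent:
\begin{enumerate}
\item[(i)] $\liminf_n\sqrt n\,\EE W_1(\mu_n,\mu)<\infty$;
\item[(ii)] $\Res(\mu)<\infty$;
\item[(iii)] $\sqrt n(\mu_n-\mu)$ converges in law in $\mathcal F$, that is, the $1$-Lipschitz functions vanishing at the origin form a $\mu$-Donsker class.
\end{enumerate}
\end{theorem}

\medskip

The study of $\EE W_1(\mu_n,\mu)$ for general laws goes back to Dudley \cite{Dud}. On the line, both questions are completely understood. If $U$ denotes the distribution function, the central limit theorem holds if and only if $\int\sqrt{U(1-U)}<\infty$, see del Barrio, Gin\'e and Matr\'an \cite{BGM}, and Gin\'e and Zinn \cite{GZ} for bounded Lipschitz functions. Two-sided bounds for all laws and all $n$ are given by Bobkov and Ledoux \cite{BL19}. These results rest on the fact that a flow on the line is determined by its divergence.

In the plane, Ajtai, Koml\'os and Tusn\'ady \cite{AKT} found the order $\sqrt{\ln n/n}$ for the uniform law on a square. For this law even the limiting constant is now identified, by Armegioiu, Goldman, Grotto and Trevisan on the torus and by Huang, Wang, Wu and Meng on the square; see \cite{HWWM} for both. The same order is an upper bound for every law on the square \cite{Tal92,BL21}. Upper bounds that adapt to the law are obtained by summing over dyadic scales \cite{Dud,FG,WB}, but they lose a factor $\sqrt{\ln n}$ already in the uniform case. Majorizing measures \cite{Tal21} describe the associated Gaussian supremum through an optimization over the space of test functions. To our knowledge, no geometric two-sided bound and no geometric criterion for the central limit theorem were available for all planar laws.

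\medskip

Our last result says how much the dyadic scales do determine. Let $\D_j$ be the family of half-open dyadic squares of side $2^{-j}$.

\begin{theorem}\label{thm:dyadic}
{\rm(i)} Let $\mu$ be supported in the unit disc and set
$b_j:=2^{-j}\sum_{Q\in\D_j}\min\{\sqrt{\mu(Q)},\sqrt n\,\mu(Q)\}$. Then
\begin{equation}\label{eq:dyadic}
\Big(\sum_{j\ge0}b_j^2\Big)^{\frac12}\les1+\sqrt n\,\EE W_1(\mu_n,\mu)\les\sum_{j\ge0}\frac{b_j}{\sqrt{j+1}}.
\end{equation}
{\rm(ii)} There are laws $\mu,\mu'$ on $[0,1)^2$ with $\Res(\mu)<\infty=\Res(\mu')$ such that, for every $j$, the family $(\mu'(Q))_{Q\in\D_j}$ is a permutation of $(\mu(Q))_{Q\in\D_j}$.
\end{theorem}

\begin{remark}
The classical dyadic upper bound is $\sum_jb_j$. Since $b_j\les\min\{1,\sqrt n2^{-j}\}$, with comparable sides for the uniform law, \eqref{eq:dyadic} contains the orders found in \cite{AKT,Tal92}. For large $n$, its two ends differ at most by a factor of order $\sqrt{\ln\ln n}$. By part {\rm(ii)}, no function of the unordered dyadic masses can close this gap.
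\end{remark}

\begin{remark}
The ansatz of Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS}, see also \cite{AST}, replaces optimal transport by the Poisson equation. Theorem \ref{thm:main} shows that, after an initial displacement from $\mu$ to $\nu$, the linear equation $-\nabla\cdot\sigma\nabla u=\nu_n-\nu$ gives the right order for every law, provided the deterministic coefficient $\sigma$ is optimized. On a finite graph, this optimization is the convex program studied by Ghosh, Boyd and Saberi \cite{GBS}.
\end{remark}

\begin{remark}
The upper bound in Theorem \ref{thm:main} holds in any dimension. Our lower bound uses $d=2$ through the monotonicity of the sequence \eqref{eq:aj} below. We make no claim for $d\ge3$, or for $W_p$ with $p>1$.
\end{remark}

\subsection{Main steps in the proof of Theorem \ref{thm:main}}

The upper bound is a variance computation in $L^2(\sigma)$, see Lemma \ref{lem:upper}. For the lower bound we take $\nu=\mu_n$, so that it suffices to understand measures $\mu=\sum_{i=1}^Np_i\delta_{z_i}$ with distinct atoms. For these we set
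\begin{align*}
\Lambda(\mu)&:=\sup\Big\{\sum_i\sqrt{p_i}\,F_i(z_i)\ \Big|\ F\colon\R^2\to\R^N,\ |\nabla F|\le1,\ F(0)=0\Big\},\\
G(\mu)&:=\EE\sup\Big\{\sum_i\sqrt{p_i}\,g_i\,h(z_i)\ \Big|\ \Lip h\le1,\ h(0)=0\Big\},
\end{align*}
where $g$ is a standard Gaussian vector.\footnote{Matrices carry the Hilbert--Schmidt norm, and $|\nabla F|\le1$ means that $F$ is Lipschitz and the bound holds a.~e.} By duality, $\Res\les\Lambda$, see Lemma \ref{lem:dual}. The heart of the matter is the inequality
\begin{equation}\label{eq:goal}
\Lambda(\mu)\les G(\mu).
\end{equation}
The function $h=F\cdot g$ has the right correlation with $g$, but its gradient is only bounded in mean square at each point. We have to make it bounded.

\medskip

For this we group the dyadic levels according to the size of
\begin{equation}\label{eq:aj}
a_j:=\sum_{Q\in\D_j}a(Q),\qquad a(Q):=\sqrt{\mu(Q)|Q|}.
\end{equation}
This number bounds the contribution of level $j$, and it is non-increasing in $j$ by the Cauchy--Schwarz inequality. The $t$-th \emph{generation} consists of the levels on which $a_j$ is of order $2^{-300t}$. In that generation we can afford to waste exponentially many levels. This leaves room for \emph{checkpoints}, which are levels at which $F$ is almost affine on most squares, see Lemma \ref{lem:flat}.

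We build $h$ from coarse to fine scales and switch off the new increments wherever the gradient has become too large. For the uniform law, this is the construction of \cite{AKT}, in the martingale form of Huesmann, Mattesini and Otto \cite{HMO}. For a general law, the variances of the increments need not have a bounded sum, because $F$ may flatten again on the sets that carry later generations. The function $h$ must imitate this. At a checkpoint we therefore write it locally as $(F(x),x)\cdot\xi$ and project the \emph{state} $\xi$ onto the tangent plane of the graph of $F$. The projection does not increase $|\xi|$, and the next increment is driven by noise orthogonal to this plane. Hence the covariance of $\xi$ stays bounded. As $\xi$ lies in a plane, the increments are switched on with probability at least $\frac12$, however many generations there are.

Finally, the increments themselves must be truncated, which perturbs the covariance. Averaging about $t$ different truncations, see Lemma \ref{lem:trunc}, makes this perturbation of order $t^{-3/2}$ in generation $t$, and thus summable. The construction is carried out in Lemma \ref{lem:key}.

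\section{Proofs}

\subsection{The upper bound and the dual problem}

\begin{lemma}\label{lem:upper}
If $\Res(\mu)<\infty$, then $\EE W_1(\mu_n,\mu)\le\Res(\mu)/\sqrt n$, and $\sqrt n(\mu_n-\mu)$ converges in law in $\mathcal F$.
\end{lemma}

\begin{proof}
Let $\iint R_\sigma\,d\mu\,d\mu<\infty$, and pick a point $o$ with $\int R_\sigma(y,o)\,d\mu(y)<\infty$. Let $\mathcal X$ be the closure in $L^2(\sigma;\R^2)$ of the gradients of Lipschitz functions. For $\mu$-a.~e.~$y$ there is $V_y\in\mathcal X$ with $h(y)-h(o)=(\nabla h,V_y)_{\mathcal X}$ for all Lipschitz $h$, and $\|V_y-V_{y'}\|_{\mathcal X}^2=R_\sigma(y,y')$. The map $y\mapsto V_y$ is weakly measurable with values in a separable space, hence measurable, and it is square integrable. We have
\[
\int h\,d(\mu_n-\mu)=\Big(\nabla h,\ \frac1n\sum_{i\le n}(V_{X_i}-\EE V_{X_i})\Big)_{\mathcal X},\qquad\|\nabla h\|_{\mathcal X}\le\Lip h.
\]
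The two claims follow from the additivity of the variance and the central limit theorem in the Hilbert space $\mathcal X$.
\end{proof}

The dual of the resistance problem is
\[
H(\mu):=\sup\int F\cdot\psi\,d\mu,
\]
where the supremum runs over all $N$ and all $F,\psi\colon\R^2\to\R^N$ such that $|\nabla F|\le1$, $\psi$ is bounded, $\int\psi\,d\mu=0$ and $\int\psi\otimes\psi\,d\mu\le{\rm Id}$. For finitely supported $\mu$ we have
\begin{equation}\label{eq:HL}
H(\mu)\le\Lambda(\mu),
\end{equation}
because the functions $\sqrt{p_i}\,(F-F(0))\cdot\psi(z_i)$ form a competitor for $\Lambda$.

\begin{lemma}\label{lem:dual}
For every $\mu$ with finite first moment, $\Res(\mu)\les H(\mu)$.
\end{lemma}

\begin{proof}
Since $H=H(\mu)$ vanishes only for Dirac masses, we may assume $0<H<\infty$. Take increasing finite Borel partitions $\mathcal P_k$ of $\R^2$, with $\mathcal P_0$ trivial, such that the cells containing any given point shrink to that point. For $k<l$, let $U_{k,l}\subset L^2(\mu)$ consist of the $\mathcal P_l$-measurable functions with zero conditional expectation given $\mathcal P_k$. Define $H_{k,l}$ like $H$, but with the components of $\psi$ in $U_{k,l}$.

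For disjoint intervals $(k,l]$, the spaces $U_{k,l}$ are orthogonal. We may thus concatenate their competitors, multiplying the maps $F$ by numbers whose squares sum to one. This gives $\sum H_{k,l}^2\le H^2$. Consequently $\sup_lH_{k,l}\to0$ as $k\to\infty$, and we find $0=k_0<k_1<\dots$ with $H_{k_q,k_{q+1}}\le2^{-q}H$.

Let $(\psi_i^q)_i$ be an orthonormal basis of $U_{k_q,k_{q+1}}$. Call $V\in L^1(\R^2;\R^2)$ a flow for a measure $m$ if $\int h\,dm=\int\nabla h\cdot V$ for all Lipschitz $h$. Every $m$ with zero mass and finite first moment has a flow.\footnote{For $\delta_x-\delta_y$, average the two-segment paths through a uniform point of the disc with diameter $[x,y]$. This flow has $L^1$-norm $\les|x-y|$. Then superpose.} The gradients of Lipschitz functions form a weak-$*$ closed subspace of $L^\infty$. By the Hahn--Banach theorem, the infimum of $\int|V|$ over all families $V=(V_i)_i$ of flows for $(\psi_i^q\mu)_i$ therefore equals $\sup_{|\nabla F|\le1}\sum_i\int F_i\psi^q_i\,d\mu$. So there is such a family $V^q$ with $\int|V^q|\le2^{1-q}H$. Set
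\[
Z:=\sum_q\int|V^q|\le4H,\qquad\sigma:=\frac1Z\sum_q|V^q|.
\]
For $\mu$-a.~e.~$y,y'$, the averages over the cells containing these points are defined, and for all Lipschitz $h$ they converge to $h(y)$ and $h(y')$. That is,
\[
h(y)-h(y')=\sum_q\int\nabla h\cdot\sum_i(\psi_i^q(y)-\psi_i^q(y'))V_i^q.
\]
We apply the Cauchy--Schwarz inequality to the partial sums. Fatou's lemma and orthonormality then yield $\iint R_\sigma\,d\mu\,d\mu\le2\sum_q\int|V^q|^2/\sigma\le2Z^2$.
\end{proof}

\subsection{Three dyadic estimates}\label{sec:dyadic}

In this subsection, $\mu$ is a probability measure on the unit disc, so that $1\le a_0\le3$.

\begin{lemma}\label{lem:l2}
We have $(\sum_ja_j^2)^{1/2}\les1+H(\mu)$.
\end{lemma}

\begin{proof}
Call $Q\in\D_j$ balanced if each of its $64$ subsquares in $\D_{j+3}$ has mass at least $\mu(Q)/128>0$. For any other $Q$, strict concavity of the square root shows that the sum of $a(\cdot)$ over these subsquares is at most $(1-c)a(Q)$, with a universal $c>0$. Hence
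\[
\sum_{Q\in\D_j\ {\rm balanced}}a(Q)\ge a_j-c^{-1}(a_j-a_{j+3}).
\]
For balanced $Q$, let $Q'$ be a central subsquare and $Q''$ a corner subsquare, and set
\begin{equation}\label{eq:bumps}
d_Q:=\dist(\cdot,\R^2\setminus Q),\qquad\psi_Q:=\frac{\sqrt{\mu(Q)}}{16}\Big(\frac{1_{Q'}}{\mu(Q')}-\frac{1_{Q''}}{\mu(Q'')}\Big).
\end{equation}
Then $\int d_Q\psi_Q\,d\mu\ge a(Q)/64$. If we only use levels $j$ divisible by three, the $\psi_Q$ are centered, orthogonal and of norm at most one. For finitely many $t_j\ge0$ with $\sum t_j^2\le1$, the map with components $t_jd_Q$, $Q\in\D_j$, is admissible. Therefore $\sum_{3|j}t_ja_j\les H+a_0$. The claim follows since $a_j$ is monotone.
\end{proof}

From now on we allow the dyadic grid to be translated, while $a_j$ keeps referring to the standard grid. A translated square is covered by four standard ones, so that
\begin{equation}\label{eq:shift}
\sum_{Q\in\D_j}a(Q)\le4a_j.
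\end{equation}
Let $\mu=\sum_{i\le N}p_i\delta_{z_i}$ and fix a subset $I\subset\{1,\dots,N\}$. For a function $u$ and $v\in\R^N$ we write
\[
\pair uv:=\sum_{i\in I}\sqrt{p_i}\,u(z_i)\,v_i.
\]
Let $e_Q\in\R^N$ have the entry $\sqrt{p_i}$ if $i\in I$ and $z_i\in Q$, and the entry $0$ otherwise. Let $\Pi_j$ be the orthogonal projection onto the span of the $e_Q$ with $Q\in\D_j$. For large $j$ it is the projection onto the coordinates in $I$. For $Q\in\D_i$ and $j>i$, let $g_{Q,j}$ be the projection of $g$ onto the orthogonal complement of $e_Q$ in the span of $\{e_{Q'}\,|\,Q'\in\D_j,\ Q'\subset Q\}$. Thus $(\Pi_j-\Pi_i)g=\sum_{Q\in\D_i}g_{Q,j}$, with independent summands.

If $v=\Pi_jv$, then $\pair uv=\sum_{Q'\in\D_j}(e_{Q'}\cdot v)\,\bar u_{Q'}$, where $\bar u_{Q'}$ is a deterministic weighted mean of values of $u$ in $Q'$. Write $\|\cdot\|_2$ for the norm in $L^2(\P)$. If in addition $v$ is an orthogonal projection of $g$, we obtain for every random function $u$
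\begin{equation}\label{eq:crude}
|\EE\pair uv|\le\sum_{Q'\in\D_j}\sqrt{\mu(Q')}\,\sup_{x\in Q'}\|u(x)\|_2.
\end{equation}
For $v=g_{Q,j}$, only the squares $Q'\subset Q$ are needed in this sum.

\begin{lemma}\label{lem:flow}
Let $Q\in\D_i$, $j>i$, and let $u$ be a random Lipschitz function with $\|\nabla u(x)\|_2\les1$ for a.~e.~$x\in Q$. Then
\begin{equation}\label{eq:flow}
|\EE\pair u{g_{Q,j}}|\les a(Q)+\int_Q\|\nabla u\|_2\,S,\qquad S^2(x):=\sum_{k=i}^j\frac{\mu(Q_k(x))}{|Q_k(x)|},
\end{equation}
where $Q_k(x)$ is the square of $\D_k$ containing $x$. In particular,
\begin{equation}\label{eq:flow2}
|\EE\pair u{g_{Q,j}}|\les\sqrt{j-i}\;a(Q).
\end{equation}
\end{lemma}

\begin{proof}
For $Q'\in\D_j$, $Q'\subset Q$, set $q_{Q'}:=e_{Q'}\cdot g_{Q,j}$. Then $\sum q_{Q'}=0$, and $\|\sum c_{Q'}q_{Q'}\|_2^2\le\sum c_{Q'}^2\mu(Q')$ for deterministic coefficients. Replacing $\bar u_{Q'}$ by $\fint_{Q'}u$ produces an error $\les\sum a(Q')\le a(Q)$.

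If $P'$ is a quarter of a square $P$, the $L^1$-Poincar\'e inequality shows that $\fint_{P'}u-\fint_Pu=\int_P\nabla u\cdot V$ for a deterministic field with $|V|\les|P|^{-1/2}$. Summing over the ancestors of $Q'$, we get $\fint_{Q'}u-\fint_Qu=\int_Q\nabla u\cdot V_{Q'}$. Here $|V_{Q'}(x)|^2\les|P|^{-1}$, with $P$ the smallest dyadic square containing both $x$ and $Q'$. Hence $\|\sum q_{Q'}V_{Q'}(x)\|_2\les S(x)$, which gives \eqref{eq:flow}. For \eqref{eq:flow2}, use $\int_QS^2=(j-i+1)\mu(Q)$.
\end{proof}

We fix a smooth radial probability density $\varphi$ supported in the unit disc, with dilates $\varphi_\rho$. Let $\Phi$ be a map from $\R^2$ to a Euclidean space with $|\nabla\Phi|\le2$. For a square $Q$ of side $r$ and center $x_Q$, set $A_Q:=\fint_Q\nabla\Phi$. We call $Q$ \emph{$\gamma$-flat} if
\[
|\Phi(x)-\Phi(x_Q)-A_Q(x-x_Q)|\le\gamma^2r\quad\mbox{for}\quad|x-x_Q|\le2r/\gamma.
\]
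The next lemma is a weak form of Dorronsoro's theorem \cite{Dor}. We include the proof because we need a constant that is polynomial in $\gamma^{-1}$ and independent of the target dimension.

\begin{lemma}\label{lem:flat}
For $0<\gamma\le\frac12$ and every dyadic square $Q_0$, the areas of the dyadic squares $Q\subset Q_0$ that are not $\gamma$-flat have sum $\les\gamma^{-30}|Q_0|$.
\end{lemma}

\begin{proof}
Let $\delta:=c\gamma^5$ with a small universal $c$, and $U_r:=(\varphi_{\delta r}-\varphi_{r/\delta})*\nabla\Phi$. Let $Q$ have side $r$ and let $B:=B(x_Q,2r/\gamma)$. We have $|\Phi-\varphi_{\delta r}*\Phi|\les\delta r$ and $|\nabla^2\varphi_{r/\delta}*\Phi|\les\delta/r$. If $|U_r|\le c\gamma^4$ on $B$, it follows that $\Phi$ differs on $B$ from an affine map by $O(c\gamma^3r)$. By the divergence theorem, the slope of this map is $A_Q+O(c\gamma^3)$. For small $c$, the square $Q$ is then $\gamma$-flat.

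Otherwise, since $|\nabla U_r|\les(\delta r)^{-1}$, we have $\int_{2B}|U_r|^2\ges\gamma^8(\gamma^4\delta r)^2\ges\gamma^{26}|Q|$. The discs $2B$ of one level have overlap $\les\gamma^{-2}$. If $r\le\delta|Q_0|^{1/2}$, then $U_r$ on $2B$ only involves $\nabla\Phi$ on a fixed dilate of $Q_0$. Since
\[
\sum_{r\ {\rm dyadic}}|\hat\varphi(\delta rk)-\hat\varphi(rk/\delta)|^2\les\ln\frac1\delta\quad\mbox{for all }k\in\R^2,
\]
Plancherel's theorem bounds the contribution of these levels by $C\gamma^{-28}\ln(1/\delta)|Q_0|$. There are $\les\ln(1/\delta)$ other levels, each contributing at most $|Q_0|$.
\end{proof}

\subsection{The averaged truncation}

We average the Lipschitz truncations of Acerbi and Fusco \cite{AF} over $K$ dyadic thresholds. The point is the factor $1/K$ in the second estimate below. We write $f^*$ for a sufficiently large universal multiple of the Hardy--Littlewood maximal function of $|\nabla f|$.

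\begin{lemma}\label{lem:trunc}
Let $f$ be a Lipschitz function vanishing outside a square, and let $K\ge1$ be an integer. There are a Lipschitz function $\tilde f$, vanishing outside the same square, and a function $\kappa\colon\R^2\to[0,1]$ such that a.~e.
\begin{equation}\label{eq:trunc}
|\nabla\tilde f|\le\frac1K,\qquad|\nabla\tilde f-\kappa\nabla f|\le\frac{2f^*}K,\qquad|\nabla\tilde f-\nabla f|\le3\cdot4^K(f^*)^2.
\end{equation}
The map $f\mapsto\tilde f$ is odd.
\end{lemma}

\begin{proof}
Recall that $\fint_{B(x,r)}|f-f(x)|$ is at most $Cr$ times the maximal function of $|\nabla f|$ at $x$. Hence $f$ is $\tau$-Lipschitz on the union of $\{f^*\le\tau\}$ and the complement of the square. Let $f_\tau$ be the mean of the largest and the smallest $\tau$-Lipschitz extension from this set. It is odd in $f$, and $\nabla f_\tau=\nabla f$ a.~e.~on $\{f^*\le\tau\}$. Set
\[
\tilde f:=\frac1K\sum_{k=K+1}^{2K}f_{2^{-k}},\qquad\kappa:=\frac1K\#\{K<k\le2K\,|\,f^*\le2^{-k}\}.
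\]
The first two estimates follow by summing geometric series. For the third, note that $\nabla\tilde f=\nabla f$ a.~e.~on $\{f^*\le4^{-K}\}$, and that $|\nabla\tilde f-\nabla f|\le3f^*$ a.~e.
\end{proof}

\subsection{Key step: From vector-valued to scalar test functions}

\begin{lemma}\label{lem:key}
For every finitely supported probability measure $\mu$ on the unit disc, $\Lambda(\mu)\les1+G(\mu)$.
\end{lemma}

\begin{proof}
Let $F$ be optimal for $\Lambda=\Lambda(\mu)$; then $F_i(z_i)\ge0$ for all $i$. We set
\[
\Phi(x):=(F(x),x)\in\R^N\times\R^2,
\]
and use $A_Q$ and flatness with respect to this map. Let $P_Q$ be the orthogonal projection onto the range of $A_Q$, which is a plane. A large integer $K_0$ will be fixed at the end of Step 4. Until then, constants do not depend on $K_0$ unless they are written $C(K_0)$.

\medskip

{\sc Step 1}. Generations and checkpoints. For $t\ge0$ we define the $t$-th generation and its parameters\footnote{whose dependence on $t$ we suppress} by
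\[
J_t:=\{j\ge0\,|\,2^{-300(t+1)}<a_j/a_0\le2^{-300t}\},
\]
\[
L:=\#J_t,\qquad K:=K_0+t,\qquad\eps:=2^{-K},\qquad\gamma:=\eps^8.
\]
The $J_t$ are consecutive intervals. By \eqref{eq:shift}, Lemma \ref{lem:l2} and \eqref{eq:HL},
\begin{equation}\label{eq:gen}
\sum_{Q\in\D_j}a(Q)\les2^{-300t}\quad\mbox{for }j\in J_t,\qquad2^{-300t}\sqrt L\les1+\Lambda.
\end{equation}
A generation is \emph{long} if $L\ge\eps^{-300}$. Since $a_j\le\sqrt N2^{-j}$, all generations are finite and only finitely many are long. In a long generation we set $\ell:=\lfloor\eps^6L\rfloor\ge\eps^{-294}$, pick an offset $s\in\{0,\dots,\ell-1\}$, and declare the levels
\[
\min J_t+s+b\ell,\qquad b=0,\dots,\eps^{-6}-2,
\]
to be \emph{checkpoints}. The next checkpoint after any of these, even if it belongs to a later generation, is at least $\ell$ levels away. We choose the offsets and the translation of the grid (in $[0,1)^2$) uniformly and independently. The average over these choices is denoted by $\Av$, while $\EE$ refers to $g$ only.

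Let $Q$ be a square of side $r$ at a checkpoint. We call it flat if it is $\gamma$-flat for the $\gamma$ of its generation. Its \emph{children} are its subsquares at the next checkpoint. Its \emph{core} $Q^\circ$ is the concentric square of side $(1-8\gamma)r$, which is a union of children. We use the cut-off function
\[
\chi_Q:=\min\Big\{1,\Big(\frac{\dist(\cdot,\R^2\setminus Q)}{\gamma r}-1\Big)_+\Big\}.
\]
We call $Q$ \emph{live} if it lies in the cores of all its ancestors at earlier checkpoints.

Let $I$ be the set of those $i$ for which $z_i$ lies in a core at every checkpoint. We use the notation of Section \ref{sec:dyadic} with this $I$. A given index is missing from $I$ with probability at most $16\sum_t\eps^{-6}\gamma\le\frac12$. Therefore
\begin{equation}\label{eq:half}
\Av T\ge\frac\Lambda2,\qquad\mbox{where}\quad T:=\sum_{i\in I}\sqrt{p_i}\,F_i(z_i)=\EE\pair{F\cdot g}g.
\end{equation}

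\medskip

{\sc Step 2}. Reduction to good squares. A \emph{block square} is a square $Q$ at a checkpoint which is not the last one of its generation. With $j$ the next checkpoint, we write
\[
g_Q:=g_{Q,j},\qquad T_Q:=\EE\pair{F\cdot g_Q}{g_Q}.
\]
Note that $g_Q=0$ unless $Q$ is live. A block square is \emph{good} if it is flat and its non-flat children cover at most the fraction $\eps^6$ of it. We claim that
\begin{equation}\label{eq:good}
\frac\Lambda2\le\Av\sum_{Q\ {\rm good}}T_Q+C2^{-K_0}(1+\Lambda)+C(K_0).
\end{equation}

The expression $\EE\pair{F\cdot v}v$ is additive when $v$ is split into independent centered parts. The part $\Pi_0g$ contributes $O(1)$ by \eqref{eq:crude}. By \eqref{eq:flow2} and \eqref{eq:gen}, the increments $(\Pi_{j+1}-\Pi_j)g$ with $j$ in a subinterval $J\subset J_t$ together contribute $O(2^{-300t}\sqrt{\#J})$. For a generation that is not long, this is $O(2^{-300t}\eps^{-150})$, with sum $C(K_0)$. In a long generation, the blocks leave out two intervals of length at most $3\ell$, which contribute $O(\eps^3(1+\Lambda))$.

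It remains to discard the block squares that are not good. Let $Q_0$ be a square of level $\min J_t$. Each level is a checkpoint with probability at most $1/\ell$. Summing over the block squares of this generation that lie in $Q_0$ and are not good, we thus get from Lemma \ref{lem:flat}
\[
\Av_s\sum|Q|\les\eps^{-6}\gamma^{-30}\ell^{-1}|Q_0|\le\eps^{48}|Q_0|,
\]
where $\Av_s$ is the average over the offset. Since $\sum\mu(Q)\le\eps^{-6}\mu(Q_0)$, the Cauchy--Schwarz inequality gives $\Av_s\sum a(Q)\les\eps^{21}a(Q_0)$. By \eqref{eq:flow2}, $|T_Q|\les\sqrt L\,a(Q)$. Summing over $Q_0$ and $t$ with the help of \eqref{eq:gen}, we deduce \eqref{eq:good} from \eqref{eq:half}.

\medskip

{\sc Step 3}. The increment attached to a good square. Let $Q$ be good, of side $r$, with children $Q'$ of side $r'=2^{-\ell}r$. We set $\rho:=r'/\gamma\le\gamma r$ and
\[
w:=(1-P_Q)(g_Q,0),\qquad f:=\chi_Q\,(\varphi_\rho*\Phi-\Phi(x_Q))\cdot w,\qquad\zeta_Q:=\varphi_\rho*\tilde f,
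\]
with $\tilde f$ from Lemma \ref{lem:trunc}. Then $\zeta_Q$ vanishes outside $Q$, is an odd function of $g_Q$, and satisfies
\begin{equation}\label{eq:zeta}
|\nabla\zeta_Q|\le K^{-1},\qquad|\nabla^2\zeta_Q|\les\rho^{-1}.
\end{equation}

Since $Q$ is flat and $(1-P_Q)A_Q=0$, we have $|(1-P_Q)(\varphi_\rho*\Phi-\Phi(x_Q))|\le\gamma^2r$ on $Q$. The covariance of $g_Q$ is at most the identity, so that
\begin{equation}\label{eq:gradf}
\|\nabla f\|_2\le|\varphi_\rho*\nabla\Phi-A_Q|+\gamma\les1\quad\mbox{on }Q.
\end{equation}
For a flat child $Q'$, moving the derivative onto $\varphi_\rho$ yields
\begin{equation}\label{eq:child}
|\varphi_\rho*\nabla\Phi-A_{Q'}|\les\gamma\quad\mbox{on }B(x_{Q'},\rho)\supset Q'.
\end{equation}
By the maximal inequality in $L^2$ and the goodness of $Q$, we obtain
\begin{equation}\label{eq:Delta}
\int_{\R^2}\EE(f^*)^2\les\Delta_Q:=\sum_{Q'}|A_{Q'}-A_Q|^2|Q'|+\eps^6|Q|.
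\end{equation}

For a child $Q'\subset Q^\circ$ we decompose the slope of $\zeta_Q$ as
\begin{equation}\label{eq:slope}
v_{Q'}:=\nabla\zeta_Q(x_{Q'})=\kappa_{Q'}A_{Q'}^Tw+\eta_{Q'},\qquad0\le\kappa_{Q'}\le1.
\end{equation}
If $Q'$ is not flat, we take $\kappa_{Q'}=0$. If it is flat, we take whichever of the two random variables $0$ and $(\varphi_\rho*\kappa)(x_{Q'})$ makes $\EE|\eta_{Q'}|^2$ smaller. In all cases $\EE|\eta_{Q'}|^2\le K^{-2}$ by \eqref{eq:zeta}. Moreover $\chi_Q=1$ on $B(x_{Q'},\rho)$. For flat $Q'$, \eqref{eq:child} and the second estimate in \eqref{eq:trunc} therefore give
\[
\EE|\eta_{Q'}|^2\les\gamma^2+\frac1{K^2}\fint_{B(x_{Q'},\rho)}\EE(f^*)^2.
\]
We put $\eta_{Q'}:=0$ for children outside the core, and define the deterministic numbers
\[
y(Q'):=\fint_{Q'}\min\{1,\EE(f^*)^2\}+K^2\,\EE|\eta_{Q'}|^2.
\]
Using \eqref{eq:Delta}, $K^2\gamma^2\le\eps^6$ and once more the goodness of $Q$, we find
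\begin{equation}\label{eq:y}
0\le y(Q')\le2,\qquad\sum_{Q'}y(Q')|Q'|\les\Delta_Q.
\end{equation}

Finally, $f^*(x)$ is a seminorm of a Gaussian vector, so that $\|f^*(x)^2\|_2\les\EE f^*(x)^2$ by the equivalence of Gaussian moments \cite[Chapter 3]{LT}. Together with \eqref{eq:trunc} and \eqref{eq:gradf}, this implies
\begin{equation}\label{eq:ybounds}
\fint_{Q'}\|\nabla f\|_2\les\sqrt{y(Q')},\qquad\fint_{Q'}\|\nabla(f-\tilde f)\|_2\les\eps^{-2}y(Q').
\end{equation}

\medskip

{\sc Step 4}. Reduction to active squares. We set $y:=0$ on all checkpoint squares that are not children of good squares. Within one long generation, let $Y(x)$ be the sum of $y$ over the checkpoint squares containing $x$, and let $Y(Q)$ be the sum over those containing $Q$, including $Q$ itself. A good square $Q$ is \emph{active} if
\[
Y(Q)\le\sqrt K\qquad\mbox{and}\qquad\Gamma_Q:=\EE\pair{\zeta_Q}{g_Q}>0.
\]
Active squares are live. We claim that, for a suitable universal $K_0$,
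\begin{equation}\label{eq:active}
\Lambda\les1+\Av\sum_{Q\ {\rm active}}\Gamma_Q.
\end{equation}

The matrices $A_Q$ form a bounded martingale with respect to Lebesgue measure, and a generation has fewer than $\eps^{-6}$ checkpoints. Hence the sum of the $\Delta_Q$ over the good squares of this generation inside a checkpoint square $P$ is $\les|P|$. Recall the energy inequality \cite{Gar}: if an adapted nonnegative sequence has all conditional expected tail sums bounded by $C$, then the $p$-th moment of its sum is at most $p!\,C^p$. In view of \eqref{eq:y}, it yields for every square $Q_0$ of level $\min J_t$
\begin{equation}\label{eq:Y}
\fint_{Q_0}Y^{15}\les1.
\end{equation}
The maximal density $m(x):=\max_{k\in J_t}\mu(Q_k(x))/|Q_k(x)|$ satisfies the weak $L^1$ estimate, and hence
\begin{equation}\label{eq:m}
\fint_{Q_0}m^{3/4}\les\Big(\frac{\mu(Q_0)}{|Q_0|}\Big)^{3/4}.
\end{equation}

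Next we observe that for good $Q$
\begin{equation}\label{eq:compare}
|T_Q-\EE\pair f{g_Q}|+|\Gamma_Q-\EE\pair{\tilde f}{g_Q}|\les a(Q)/\gamma.
\end{equation}
Indeed, $\pair1{g_Q}=0$, so that in $T_Q$ we may replace $F\cdot g_Q$ by $(\Phi-\Phi(x_Q))\cdot(g_Q,0)$. The part $(\Phi-\Phi(x_Q))\cdot P_Q(g_Q,0)$ is a sum of two deterministic functions of size $\les r$ on $Q$, with Gaussian coefficients of variance at most one. It contributes $O(r\sqrt{\mu(Q)})=O(a(Q))$. Each of the two mollifications changes the values by $O(\rho)$ in $L^2(\P)$, which costs $O(a(Q)/\gamma)$ by \eqref{eq:crude}. Lastly, $\chi_Q(z_i)=1$ for $i\in I$ with $z_i\in Q$. This proves \eqref{eq:compare}. The sum of these errors over all good squares is $\les\sum_t\eps^{-14}2^{-300t}\le C(K_0)$.

We now apply \eqref{eq:flow} to $u=f-\tilde f$ if $Y(Q)\le\sqrt K$, and to $u=f$ otherwise. The function $S$ is constant on each child and $S\les\sqrt{\ell m}$, so that we can insert \eqref{eq:ybounds}. In the second case we also use that the sum of $\sqrt y$ over the checkpoint squares containing a point is at most $\eps^{-3}\sqrt Y$. Since $\ell\le\eps^6L$, the integrals in \eqref{eq:flow}, summed over the good squares of the generation in $Q_0$, are bounded by a constant times
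\[
\sqrt L\int_{Q_0}\sqrt m\,\Big(\eps Y+\sqrt Y\,1_{Y>\sqrt K}\Big)\le\sqrt L\int_{Q_0}\sqrt m\,\Big(\eps Y+\frac{Y^5}{K^2}\Big)\les\frac{\sqrt L}{K^2}\,a(Q_0).
\]
The last step is H\"older's inequality with \eqref{eq:Y} and \eqref{eq:m}. We sum over $Q_0$ and $t$ using \eqref{eq:gen}, and drop the terms with $\Gamma_Q\le0$. Then \eqref{eq:good} turns into
\[
\frac\Lambda2\le\Av\sum_{Q\ {\rm active}}\Gamma_Q+\frac C{K_0}(1+\Lambda)+C(K_0).
\]
We fix $K_0$ so large that $C/K_0\le\frac14$, which proves \eqref{eq:active}, and that $\sum_t(\sqrt K+2)K^{-2}\le1$. By the definition of active squares and \eqref{eq:y}, the latter condition ensures that along every decreasing chain of checkpoint squares, through all generations,
\begin{equation}\label{eq:budget}
\sum_{Q'\ \mbox{\scriptsize with active parent}}\EE|\eta_{Q'}|^2\le1.
\end{equation}

\medskip

{\sc Step 5}. The state. From now on the grid and the offsets are fixed. To every live checkpoint square $Q$ we attach a random vector $\xi_Q\in\R^N\times\R^2$ and the switch
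\[
\theta_Q:=1\ \mbox{ if $Q$ is active and }|\xi_Q|\le4,\qquad\theta_Q:=0\ \mbox{ otherwise}.
\]
At the first checkpoint, $\xi_Q:=0$. For a child $Q'\subset Q^\circ$ we set\footnote{Products with $\theta_Q$ are read as zero if $Q$ is not active.}
\[
\bar\xi_{Q'}:=\xi_Q+\theta_Q(0,v_{Q'}),\qquad
\xi_{Q'}:=\begin{cases}P_{Q'}\bar\xi_{Q'}&\mbox{if $Q'$ is flat},\\ \bar\xi_{Q'}&\mbox{otherwise}.\end{cases}
\]
For $Q\in\D_i$, both $\xi_Q$ and $\theta_Q$ are functions of $\Pi_ig$, and hence independent of $g_Q$. Since $|v_{Q'}|\le1$, induction gives $|\xi_Q|\le5$ and $|\bar\xi_{Q'}|\le5$. We claim that
\begin{equation}\label{eq:on}
\P(\theta_Q=1)\ge\frac12\quad\mbox{for every active }Q.
\end{equation}

To this end we prove by induction that for all deterministic vectors $e$
\begin{equation}\label{eq:cov}
\EE(\xi_Q\cdot e)^2\le c_Q|e|^2,\qquad c_Q:=2+2\sum_{P}\EE|\eta_P|^2,
\end{equation}
where $P$ runs over the checkpoint squares $P\supset Q$ with active parent. The passage from $Q$ to $Q'$ is obvious if $Q$ is not active, so let $Q$ be active. The slope $v_{Q'}$ is odd in $g_Q$, so the two summands of $\bar\xi_{Q'}$ have no mixed second moments. If $Q'$ is not flat, then $v_{Q'}=\eta_{Q'}$ and \eqref{eq:cov} follows for $Q'$.

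If $Q'$ is flat, we may assume $e=P_{Q'}e$. By the form of $\Phi$, this means $e=A_{Q'}e'$, where $e'\in\R^2$ consists of the last two coordinates of $e$. Thus \eqref{eq:slope} gives
\[
(0,v_{Q'})\cdot e=\kappa_{Q'}\,w\cdot e+\eta_{Q'}\cdot e'.
\]
Since $Q$ is flat, $\xi_Q=P_Q\xi_Q$, whereas $\EE(w\cdot e)^2\le|(1-P_Q)e|^2$. Using $c_Q\ge2$, we conclude
\[
\EE(\xi_{Q'}\cdot e)^2\le c_Q|P_Qe|^2+2|(1-P_Q)e|^2+2\,\EE|\eta_{Q'}|^2|e|^2\le c_{Q'}|e|^2.
\]
This proves \eqref{eq:cov}. By \eqref{eq:budget}, $c_Q\le4$. For active $Q$, the state lies in a deterministic plane, so that $\EE|\xi_Q|^2\le8$. Chebyshev's inequality yields \eqref{eq:on}.

\medskip

{\sc Step 6}. The scalar test function. For a live child $Q'$ of $Q$, with center $x'$ and side $r'$, we define the correction
\[
u_{Q'}:=\chi_{Q'}\Big[(\Phi-\Phi(x'))\cdot(\xi_{Q'}-\bar\xi_{Q'})-\theta_Q\big(\zeta_Q-\zeta_Q(x')-v_{Q'}\cdot(\,\cdot-x')\big)\Big].
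\]
The vector $\xi_{Q'}-\bar\xi_{Q'}$ vanishes unless $Q'$ is flat, and it is then orthogonal to the range of $A_{Q'}$. The second term only occurs if $Q$ and $Q'$ belong to the same generation, and it is $O(r'^2/\rho)$ on $Q'$ by \eqref{eq:zeta}. So the bracket is $O(\gamma r')$ on $Q'$, with the $\gamma$ of $Q'$, and therefore
\begin{equation}\label{eq:u}
|u_{Q'}|\les r',\qquad|\nabla u_{Q'}|\les1.
\end{equation}
With $u_Q:=0$ at the first checkpoint, we set
\[
h:=\sum_{Q\ {\rm live}}(u_Q+\theta_Q\zeta_Q).
\]
This is a finite sum. By induction over the checkpoints, the partial sum up to the level of a live square $Q$ equals $\Phi\cdot\xi_Q+\theta_Q\zeta_Q+{\rm const}$ on $Q^\circ$. Now let $Q'$ be the smallest live square containing a given point. Apart from the two terms belonging to $Q'$, only the partial sum up to its parent contributes there. By $|\xi_Q|\le5$, \eqref{eq:zeta} and \eqref{eq:u}, we obtain $\Lip h\les1$. Also $|h|\les1$, since $h$ vanishes on the boundaries of the squares in $\D_0$. As $h$ only depends on $(g_i)_{i\in I}$, this shows
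\[
\EE\pair hg=\EE\sum_{i\le N}\sqrt{p_i}\,g_i\,h(z_i)\les1+G(\mu).
\]

On the other hand, let $Q\in\D_i$ be active. The three vectors $\Pi_ig$, $g_Q$ and $g-\Pi_ig-g_Q$ are independent. The switch $\theta_Q$ depends on the first one, and $\zeta_Q$ is odd in the second one. Hence, by \eqref{eq:on},
\[
\EE\pair{\theta_Q\zeta_Q}g=\P(\theta_Q=1)\,\Gamma_Q\ge\tfrac12\Gamma_Q.
\]
For $Q'\in\D_j$, the correction $u_{Q'}$ is a function of $\Pi_jg$. By \eqref{eq:crude} and \eqref{eq:u}, $|\EE\pair{u_{Q'}}g|=|\EE\pair{u_{Q'}}{\Pi_jg}|\les a(Q')$, and these terms have sum $\les\sum_t\eps^{-6}2^{-300t}\les1$. We conclude that $\sum_{Q\ {\rm active}}\Gamma_Q\les1+G(\mu)$ for every choice of the grid and the offsets. Together with \eqref{eq:active}, this proves the lemma.
\end{proof}

\subsection{From Gaussian charges to empirical measures}

\begin{lemma}\label{lem:emp}
For every $\mu$ with finite first moment, $\EE H(\mu_n)\les\sqrt n\,\EE W_1(\mu_n,\mu)$.
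\end{lemma}

\begin{proof}
{\sc Step 1}. Proof of \eqref{eq:goal} for every finitely supported measure $\nu$. Let $\nu^k$ be the restriction of $\nu$ to the annulus $\{2^k\le|x|<2^{k+1}\}$. By Lemma \ref{lem:key} and scaling,
\[
\Lambda(\nu)\le\sum_k\Lambda(\nu^k)\les\sum_k\Big(2^k\sqrt{\nu^k(\R^2)}+G(\nu^k)\Big)\les\sum_kG(\nu^k),
\]
where the last step uses the test functions $\pm|x|$. Take an optimal $h_k$ for $G(\nu^k)$ that only depends on the Gaussian variables of the $k$-th annulus. Multiply it by a cut-off function that equals one on this annulus, is supported in its union with the two adjacent annuli, and has gradient $\les2^{-k}$. The sum of these products has Lipschitz constant $\les1$. By independence, its expected pairing with the Gaussian charges is $\sum_kG(\nu^k)$, which is thus $\les G(\nu)$.

\medskip

{\sc Step 2}. Random signs. Let $\nu=\frac1n\sum_i\delta_{x_i}$, where repetitions are allowed. For i.~i.~d.~symmetric variables $\alpha_i$ we write
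\[
G_\alpha(\nu):=\frac1{\sqrt n}\,\EE\Big\|\sum_{i\le n}\alpha_i(\delta_{x_i}-\delta_0)\Big\|.
\]
For standard Gaussian $\alpha_i$, this is $G(\nu)$. We have
\begin{equation}\label{eq:bessel}
G_\alpha(\nu)\le\|\alpha_1\|_2\,\Lambda(\nu).
\end{equation}
Indeed, let $\beta_k$ be the sum of the $\alpha_i$ sitting at the $k$-th atom, normalized in $L^2(\P)$, and let $h$ be optimal with $h(0)=0$. By Bessel's inequality, $F_k:=\EE[\beta_kh]$ defines a competitor for $\Lambda(\nu)$, and \eqref{eq:bessel} follows.

Let $\omega_i$ be random signs. We split $g_i$ at $|g_i|=\lambda$. The bounded part is estimated by the contraction principle \cite[Theorem 4.4]{LT}, and the other part by \eqref{eq:bessel}. Step 1 then gives
\[
\Lambda(\nu)\les G(\nu)\le\lambda G_\omega(\nu)+\|g_11_{|g_1|>\lambda}\|_2\,\Lambda(\nu).
\]
For a large universal $\lambda$ we obtain $H(\nu)\le\Lambda(\nu)\les G_\omega(\nu)$.

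\medskip

{\sc Step 3}. Symmetrization. The claim is invariant under translations, so we may assume $\EE X_1=0$. Writing $\delta_{X_i}-\delta_0=(\delta_{X_i}-\mu)+(\mu-\delta_0)$, we get by symmetrization
\[
\EE G_\omega(\mu_n)\le2\sqrt n\,\EE W_1(\mu_n,\mu)+\EE|X_1|.
\]
Linear test functions, symmetrization and Khintchine's inequality show that
\[
\sqrt n\,\EE W_1(\mu_n,\mu)\ge\frac1{\sqrt n}\,\EE\Big|\sum_{i\le n}X_i\Big|\ges\EE\Big(\frac1n\sum_{i\le n}|X_i|^2\Big)^{\frac12}\ge\EE|X_1|.
\]
Together with Step 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Coupling the samples of $\mu$ and $\nu$ optimally, we obtain $\EE W_1(\mu_n,\mu)\le2W_1(\mu,\nu)+\EE W_1(\nu_n,\nu)$. The upper bound thus follows from Lemma \ref{lem:upper}. Conversely, by Lemma \ref{lem:dual}, the infimum is $\les W_1(\mu,\mu_n)+H(\mu_n)/\sqrt n$ for every realization of the sample. It remains to take the expectation and to use Lemma \ref{lem:emp}.
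\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Let $(F,\psi)$ be a competitor for $H(\mu)$. By the law of large numbers, $\psi$ becomes admissible for $\mu_n$ after we subtract its empirical mean and multiply by a factor tending to one. Hence $\int F\cdot\psi\,d\mu\le\liminf_nH(\mu_n)$ almost surely. By Fatou's lemma and Lemmas \ref{lem:dual} and \ref{lem:emp},
\begin{equation}\label{eq:liminf}
\Res(\mu)\les H(\mu)\les\liminf_n\sqrt n\,\EE W_1(\mu_n,\mu).
\end{equation}
So (i) implies (ii), and (ii) implies (iii) by Lemma \ref{lem:upper}. Finally, if normalized sums of i.~i.~d.~vectors in a separable Banach space converge in law, then their expected norms are bounded \cite[Section 10.1]{LT}. Thus (iii) implies (i).
\end{proof}

\subsection{What the dyadic masses determine}

\begin{proof}[Proof of Theorem \ref{thm:dyadic}]
{\sc Step 1}. Proof of (i). For the binomial variable $n\mu_n(Q)$ we have $\EE\sqrt{\mu_n(Q)}\sim\min\{\sqrt{\mu(Q)},\sqrt n\mu(Q)\}$, that is, $\EE a_j(\mu_n)\sim b_j$. The lower bound follows from Jensen's inequality and Lemmas \ref{lem:l2} and \ref{lem:emp}. For the upper bound, symmetrization and \eqref{eq:bessel} give $\sqrt n\,\EE W_1(\mu_n,\mu)\le2\,\EE\Lambda(\mu_n)$. We estimate $\EE\pair{F\cdot g}g$, with $I$ the set of all indices, by splitting $g$ at the levels $0,1,2,4,8,\dots$. By \eqref{eq:crude}, \eqref{eq:flow2} and monotonicity,
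\[
1+\Lambda(\mu_n)\les a_0(\mu_n)+\sum_{k\ge0}2^{k/2}a_{2^k}(\mu_n)\les\sum_{j\ge0}\frac{a_j(\mu_n)}{\sqrt{j+1}}.
\]
Taking the expectation completes the proof of (i).

\medskip

{\sc Step 2}. Construction of the laws in (ii). Let $L_k:=\lceil8^k/k^2\rceil$, $j_1:=0$ and $j_{k+1}:=j_k+2+L_k$. Let $\Omega_k$ be the set of those $x\in[0,1)^2$ for which the binary digits of $x_2$ in the positions $j_i+1$ and $j_i+2$ vanish for all $i\le k$. It is a union of horizontal strips of total area $4^{-k}$. Let $Z_k$ be the set of lower left corners of the squares of $\D_{j_{k+1}}$ in $\Omega_k$. Let $\lambda_k$ be the uniform measure of mass $2^{-k}$ on $Z_k$, and $\mu:=\sum_{k\ge1}\lambda_k$.

We obtain $\Omega_k'$, $\lambda_k'$ and $\mu'$ by exchanging the digits of $x_1$ and $x_2$ in all positions $j_i+2$. This operation permutes the squares of each $\D_j$, but it breaks the strips into separated rectangles.

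\medskip

{\sc Step 3}. We show that $\Res(\mu')=\infty$. For $j_k+2\le j\le j_{k+1}-3$, all squares of $\D_j$ in $\Omega_k'$ are balanced for $\lambda_k'$, and the sum of $\sqrt{\lambda_k'(Q)|Q|}$ over them is $8^{-k/2}$. Let $\psi^k$ be the vector of the functions $\psi_Q$ from \eqref{eq:bumps}, formed with $\lambda_k'$, for these squares and for $j$ divisible by three.

Let $\Psi_k$ act separately on the two coordinates, fixing the multiples of $2^{-j_{k+1}}$. Its slope is twice the digit $j_{k+1}+2$ in the first coordinate, and twice the digit $j_{k+1}+1$ in the second. The map $F^k:=L_k^{-1/2}(d_Q\circ\Psi_k)_Q$ satisfies $|\nabla F^k|\les1$, and its gradient vanishes a.~e.~outside $\Omega_k'\setminus\Omega_{k+1}'$. Since $\Psi_k$ fixes the support of $\lambda_k'$,
\[
\int F^k\cdot\psi^k\,d\lambda_k'\ges\sqrt{L_k}\,8^{-k/2}\ge\frac1k.
\]
The gradients of the $F^k$ live on disjoint sets, so that any finite concatenation of these maps has gradient $\les1$. The concatenation of the functions $\psi^k\,d\lambda_k'/d\mu'$ is admissible for $H(\mu')$, because $(u_k)_k\mapsto\sum_ku_k\,d\lambda_k'/d\mu'$ is a contraction from $\bigoplus_kL^2(\lambda_k')$ to $L^2(\mu')$. Thus $H(\mu')\ges\sum_k1/k=\infty$. By \eqref{eq:liminf} and Lemma \ref{lem:upper}, $\Res(\mu')=\infty$.

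\medskip

{\sc Step 4}. We show that $\Res(\mu)<\infty$. The reason is that all the $\lambda_k$ can share the same horizontal conductors. Let $\pi$ be the law of a number whose digits in the positions $j_i+1$ and $j_i+2$ vanish and whose other digits are independent and fair. For $Q\in\D_{j_{k+1}}$ in $\Omega_k$, let $z_Q$ be its lower left corner and $h_Q$ the mean of $h$ over $Q$ with respect to $dx_1\,d\pi(x_2)$. We set
\begin{align*}
\En_0(h)&:=\int\!\!\int_0^1|\partial_1h|^2\,dx_1\,d\pi(x_2),\\
\En_k(h)&:=4^k\sum_{Q,Q'\ {\rm vertical\ neighbors}}(h_Q-h_{Q'})^2+4^k\sum_Q(h(z_Q)-h_Q)^2,
\end{align*}
where the sums run over these squares. Each of these forms is $\les(\Lip h)^2$, and hence so is $\En:=\En_0+\sum_kk^{-3/2}\En_k$. For every $k$, Jensen's inequality gives
\[
4^k\sum_{Q,Q'\ {\rm horizontal\ neighbors}}(h_Q-h_{Q'})^2\les\En_0(h).
\]

If a square $P\in\D_{j_k}$ meets $\Omega_k$, then $P\cap\Omega_k$ is a grid of $4M\times M$ squares $Q$, with $M=2^{L_k}$. Give the horizontal edges of this grid the conductance $1$ and the vertical ones the conductance $\delta=k^{-3/2}$. Expanding in the cosine eigenfunctions, we see that the resistance between any two of its vertices is
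\[
\les\sum_{\substack{0\le p<4M,\ 0\le q<M\\(p,q)\ne(0,0)}}\frac1{p^2+\delta q^2}\les\frac{L_k}{\sqrt\delta}+\frac1\delta.
\]
Let $R$ be the resistance defined by the form $\En$. For $z\in Z_k\cap P$ and the lower left corner $z_P$ of $P$, it follows that
\[
R(z,z_P)\les4^{-k}\big(k^{3/4}L_k+k^{3/2}\big)\les2^kk^{-5/4}.
\]
Here $z_P\in Z_{k-1}$, with $Z_0:=\{0\}$. The triangle inequality for $\sqrt R$ yields $R(z,0)\les2^kk^{-5/4}$ on $Z_k$, so that $\int R(z,0)\,d\mu\les\sum_kk^{-5/4}<\infty$. The proof of Lemma \ref{lem:upper} applies to the form $\En$, since $\En(h)\les(\Lip h)^2$ and $\mu$ is carried by a countable set. It gives $\EE W_1(\mu_n,\mu)\les n^{-1/2}$, and $\Res(\mu)<\infty$ follows from Theorem \ref{thm:clt}.
\end{proof}

\end{document}
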